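\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{situation}[theorem]{Situation}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\length}{length}

\title{Rational curves on conic bundles and moduli of general type}
\author{Claude}
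\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the birational type of spaces of rational curves on rational surfaces. We prove that every smooth cubic surface has ample classes of arbitrarily large degree in which the variety of rational curves is of general type. For conic bundles, we show that the spaces of rational curves in sufficiently positive classes are all rationally connected exactly when there are at most four singular fibers. This answers, for these surfaces, a question of de Jong on maximal rationally connected quotients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A rationally connected variety $X$ has large families of rational curves, and one would like to know how much of the geometry of $X$ passes to their parameter spaces. Are these spaces again rationally connected, at least when the curve class is positive enough? We show that this fails as badly as possible already on a cubic surface, and we find where the failure begins among conic bundles.

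\subsection*{Curves on cubic surfaces}
Our first result concerns Severi varieties of genus zero.

\begin{Lthm}\label{thm:A}
Let $X\subseteq\P^3$ be a smooth cubic surface with hyperplane class $H$, and let $\Lambda\subseteq X$ be a line. For all sufficiently large $n$, the variety of irreducible rational curves in $|(3n+1)H-n\Lambda|$ is irreducible of dimension $8n+2$ and of general type.
\end{Lthm}

On homogeneous spaces, the spaces of rational curves are rational by a theorem of Kim--Pandharipande \cite{KP01}. In general the Abel--Jacobi map is an obstruction to rational connectedness. Castravet \cite{Cas04} studied it for moduli spaces of vector bundles, and Harris--Roth--Starr \cite{HRS02} for curves of low degree on cubic threefolds. In their examples it accounts for the maximal rationally connected (MRC) quotient of the main component. A question usually attributed to de Jong asks to what extent this persists for sufficiently positive classes on other varieties.

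Non-uniruled spaces of rational curves are known on hypersurfaces of higher dimension. De Jong--Starr \cite{dJS04} found them on cubic fourfolds, using $2$-forms that come from $H^{3,1}$. Starr \cite{Sta03} obtained spaces of general type when the degree of the curves is bounded in terms of the dimension; see also \cite{BS08,Beh12}. A rational surface has no intermediate Jacobian and no transcendental cohomology, so for surfaces the question is simply whether the spaces are rationally connected. Testa \cite{Tes09} studied their irreducibility on del Pezzo surfaces. Exceptions to rational connectedness in small classes are classical: on a del Pezzo surface of degree two, the rational anticanonical curves are parametrized by a plane quartic. The issue is what happens in large classes.

\subsection*{Conic bundles}
Let $X\to\P^1$ be a smooth conic bundle surface with fiber class $F$ and with $r\ge1$ singular fibers $C_i+C_i'$. Write $M(\beta)$ for the space of free rational curves of class $\beta$.

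\begin{Lthm}\label{thm:B}
Let $\beta$ be a class such that $\mu_i\coloneqq\min\{\beta\cdot C_i,\beta\cdot C_i'\}$ is positive for all $i$.
\begin{enumerate}
\item If $\sum\mu_i\le2\,\beta\cdot F$, then $M(n\beta+bF)$ is rationally connected for all $n\ge2$ and all $b\gg_n0$.
\item If $\sum\mu_i^2>(\beta\cdot F)^2$, then for all $n\gg0$ and all $b\gg_n0$ the space $M(n\beta+bF)$ is irreducible, and its MRC quotient is of general type and has dimension $2n\,\beta\cdot F-2$.
\end{enumerate}
\end{Lthm}

\noindent If $r\le4$, then every such $\beta$ satisfies (1). If $r\ge5$, then (2) holds on an open cone containing $-K_X$. In this sense, de Jong's question has a positive answer for a conic bundle exactly when $K_X^2\ge4$.

\subsection*{Covers with divided fibers}
Both theorems follow from a statement about branched covers of the line. Fix distinct points $t_1,\dots,t_r\in\P^1$. A \emph{type} $\theta$ consists of vectors
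\[ \theta_i=(\theta_{i1}\ge\dots\ge\theta_{is_i}),\qquad 1\le i\le r,\quad s_i\ge2, \]
whose entries are positive rational numbers with sum $1$. An integer $k\ge3$ is \emph{admissible} if all $k\theta_{ij}$ are integers. Let $V_k(\theta)$ be the moduli space of simply branched covers $\varphi\colon\P^1\to\P^1$ of degree $k$,  unramified over the $t_i$, together with partitions
\[ \varphi^{-1}(t_i)=D_{i1}\sqcup\dots\sqcup D_{is_i},\qquad \#D_{ij}=k\theta_{ij}. \]
Covers are taken up to isomorphism of the source. Using the Euclidean norm, put
\[ \delta_i\coloneqq1-2\theta_{i1}+|\theta_i|^2 . \]
This is the squared distance from $\theta_i$ to the nearest coordinate vector.

\begin{Lthm}\label{thm:C}
The variety $V_k(\theta)$ is irreducible of dimension $2k-2$.
\begin{enumerate}
\item If $\sum_i(1-\theta_{i1})\le2$, then it is unirational for every admissible $k$.
\item If $\sum_i\delta_i>2$, then it is of general type for every admissible $k\ge k_0(\theta)$.
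\end{enumerate}
\end{Lthm}

\noindent No generality is required of the $t_i$. When each fiber is divided into equal parts, both sums equal $\sum(1-1/s_i)$, and the theorem is a dichotomy. A fiber cut into $s$ equal parts thus behaves like an orbifold point of order $s$, although the covers are unramified there.

\subsection*{Sketch of proofs and outline of the paper}
The main point is Theorem~\ref{thm:C}(2). Canonical class formulas for spaces of stable maps are due to Pandharipande \cite{Pan97} and de Jong--Starr \cite{dJS17}, and our computation is modeled on theirs. To apply such a formula directly, one would have to control the singularities of a compactification of $V_k(\theta)$. Instead, we test the canonical class of an arbitrary smooth model on a covering family of curves $T$. Each $T$ gives a blown-up ruled surface with a map to $\P^1$, and the blown-up points record how the covers break. Horikawa's description of deformations of maps \cite{Hor73} bounds the canonical degree of $T$ from below by a sum over these points.

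The hypothesis $\sum\delta_i>2$ makes every term positive, with one exception. When all fibers are halved, a cover can break off a piece of degree two whose fibers are again halved. We bound the number of these degenerations by a Bogomolov-type inequality for a rank two bundle.

In \S2 we prove the elementary parts of Theorem~\ref{thm:C}. In \S3 we establish the inequality for covering families, and in \S4 we evaluate it. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in \S5. In \S6 we describe what remains open.

\subsection*{Conventions}
We work over $\C$. For a smooth projective surface $X$, we denote by $M(\beta)$ the open subset of the Kontsevich space that parametrizes maps $f\colon\P^1\to X$ of class $\beta$ with $f^*T_X$ globally generated. We use the standard properties of such \emph{free} curves from \cite[II.3, II.7]{Kol96}.

\section{Covers with divided fibers}

Let $R\subseteq\P^{2k+1}$ be the open set of simply branched maps of degree $k$ that are unramified over all $t_i$. Let $R(\theta)\to R$ be the finite \'etale cover given by the choices of the $D_{ij}$. A simply branched cover of degree $k\ge3$ has monodromy group $S_k$ and no nontrivial automorphisms. Hence $V_k(\theta)=R(\theta)/\mathrm{PGL}_2$ is a finite \'etale cover of an open subset of the Hurwitz space \cite{Ful69}. It carries a universal family, and the branch divisor defines an \'etale morphism
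\[ \mathrm{br}\colon V_k(\theta)\longrightarrow\Sym^{2k-2}\P^1=\P^{2k-2}. \]

\begin{lemma}\label{lem:irreducible}
The varieties $R(\theta)$ and $V_k(\theta)$ are irreducible.
\end{lemma}

\begin{proof}
It suffices to show that $\pi_1(R)$ acts on the $r$ fibers $\varphi^{-1}(t_i)$ through the full group $S_k^r$. Take a coordinate with $t_i=0$. Writing $\varphi=\prod_{a=1}^k(z-z_a)/Q(z)$, we see that the variety of maps with an ordered $i$th fiber is irreducible. So the monodromy group surjects onto each factor.

Now choose a map with one simple ramification point over $t_i$ and none over the other marked points. Moving this branch point around $t_i$ gives a transposition in the $i$th factor and the identity in the others. The conjugates of this element generate the $i$th factor.
\end{proof}

\begin{lemma}\label{lem:interpolation}
Let $J$ be a set of pairs $(i,j)$ with $\sum_Jk\theta_{ij}\le2k+1$. Then the morphism
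\[ R(\theta)\longrightarrow\prod_{(i,j)\in J}\Sym^{k\theta_{ij}}\P^1 \]
that records the divisors $D_{ij}$ is dominant.
\end{lemma}

\begin{proof}
The tangent space of $R$ at $\varphi$ is $H^0(\varphi^*T_{\P^1})\cong H^0(\cO(2k))$. Under a first order deformation $\dot\varphi$, a point $z\in\varphi^{-1}(t_i)$ moves with velocity $-\dot\varphi(z)/\varphi'(z)$. A section of $\cO(2k)$ can take arbitrary values at $2k+1$ distinct points, so the differential is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(1)}]
Lemma~\ref{lem:interpolation} applies to $J=\{(i,j):j\ge2\}$. Once these $D_{ij}$ are fixed, the conditions $\varphi(D_{ij})=t_i$ are linear in the coefficients of $\varphi$, and $\varphi$ determines the $D_{i1}$. The generic fiber is therefore open in a linear subspace of $\P^{2k+1}$. Hence $R(\theta)$ is rational and $V_k(\theta)$ is unirational.
\end{proof}

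\section{Covering families and deformations of ruled surfaces}

\subsection{A criterion for general type}
We use the following consequence of the minimal model program.

\begin{proposition}\label{prop:criterion}
Let $V$ be a variety of dimension $n\ge2$ with a generically finite rational map to $\P^n$. Suppose that there is a constant $c>0$ with the following property. For every smooth projective model $W$ of $V$ on which this map is a morphism, and every very ample divisor $H$ on $W$, we have
\[ K_W\cdot H^{n-1}\ \ge\ c\,A\cdot H^{n-1}, \]
where $A$ is the pullback of a hyperplane. Then $V$ is of general type.
\end{proposition}

\begin{proof}
By continuity the inequality holds for all nef classes $H$. Fix a model $W$ and suppose that $K_W$ is not big. Let $\epsilon_0\ge0$ be the infimum of the $\epsilon\ge0$ for which $K_W+\epsilon A$ is big. Then $K_W+\epsilon_0A$ is not big. Choose a rational number $\epsilon>\epsilon_0$ with $n(\epsilon-\epsilon_0)<c$.

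Since $A$ is base point free, there is a klt pair $(W,\Delta)$ with $\Delta\sim_\Q\epsilon A$. A klt pair with big log canonical class has a log canonical model $Y$ \cite[Theorem~1.2]{BCHM10}. Let $W'$ be a smooth projective variety mapping birationally to $W$ and to $Y$, and let $P$ be the pullback to $W'$ of the ample log canonical class of $Y$. The pullback of $K_W+\epsilon A$ is the sum of $P$ and an effective divisor that is exceptional over $Y$. Divisors exceptional over $W$ are also exceptional over $Y$. Thus
\[ (K_{W'}+\epsilon A)\cdot P^{n-1}=P^n . \]
Moreover $P-(\epsilon-\epsilon_0)A$ is not big. Siu's criterion \cite[Theorem~2.2.15]{Laz04} says that a difference $P-Q$ of nef classes is big if $P^n>nQ\cdot P^{n-1}$. Therefore
\[ K_{W'}\cdot P^{n-1}\ \le\ P^n\ \le\ n(\epsilon-\epsilon_0)\,A\cdot P^{n-1}\ <\ c\,A\cdot P^{n-1}, \]
where the last step uses that $A$ and $P$ are nef and big. This contradicts the hypothesis on $W'$.
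\end{proof}

\subsection{The surface over a general curve}
We work in the following situation until the end of \S4.

\begin{situation}\label{sit}
Let $W$ be a smooth projective model of $V_k(\theta)$ on which $\mathrm{br}$ is a morphism, and put $A=\mathrm{br}^*\cO(1)$. Let $T\subseteq W$ be a general complete intersection curve for a very ample linear system.

By Tsen's theorem, the universal curve over the generic point of $T$ extends to a $\P^1$-bundle $S_0\to T$. The universal cover is given by a pencil on $S_0$ without fixed components. Choose $S_0$ so that the self-intersection of this pencil is minimal. Blowing up the base points successively gives a smooth surface with morphisms
\[ \pi\colon S\to T,\qquad\varphi\colon S\to\P^1 . \]
Let $\Phi$ be the class of a fiber of $\varphi$, and let $\Gamma_{ij}\subseteq S$ be the closure of the generic divisor $D_{ij}$. Write
\[ \varphi^*(t_i)=\Gamma_i+\Theta_i,\qquad\Gamma_i=\sum_j\Gamma_{ij}, \]
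where $\Theta_i$ is effective and supported in fibers of $\pi$. Put $\Theta=\sum\Theta_i$ and $G=\Theta_{\mathrm{red}}$. The divisor $G$ has simple normal crossings, and its components are smooth rational curves.
\end{situation}

\begin{proposition}\label{prop:main}
In Situation~\ref{sit},
\[ K_W\cdot T\ \ge\ K_{S/T}\cdot\Phi-2\rho-\frac12K_{S/T}\cdot\Theta-\frac12\sum_{i,j}\Gamma_{ij}^2-\sum_{C\subseteq G}(C^2+1). \]
Here $\rho$ is the number of blow-ups in $S\to S_0$, and $C$ runs over the components of $G$.
\end{proposition}

\begin{proof}
We construct a sheaf that receives the first order deformations of the covers, and then compute its Euler characteristic.

\smallskip\noindent\emph{Step 1: the sheaf.}
Near a point of $\varphi^{-1}(t_i)$, take a local coordinate on $\P^1$ centered at $t_i$ and write
\[ \varphi=\vartheta\gamma,\qquad\gamma=\gamma_1\cdots\gamma_{s_i}, \]
where $\vartheta$ and $\gamma_j$ are equations for $\Theta_i$ and $\Gamma_{ij}$. The functions $\gamma/\gamma_j$ define a finite subscheme $Z_i\subseteq S$, since the $\Gamma_{ij}$ have no common components. Its length is
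\begin{equation}\label{eq:length}
\length Z_i=\sum_{j<j'}\Gamma_{ij}\cdot\Gamma_{ij'}=\frac12\Big(\Theta_i^2-\sum_j\Gamma_{ij}^2\Big).
\end{equation}
Indeed, let $I_s$ be the ideal formed in this way from $\gamma_1,\dots,\gamma_s$. Then $I_s=(\gamma_1\cdots\gamma_{s-1})+\gamma_sI_{s-1}$, and there is an exact sequence
\[ 0\to\cO/I_{s-1}\xrightarrow{\ \gamma_s\ }\cO/I_s\to\cO/(\gamma_1\cdots\gamma_{s-1},\gamma_s)\to0 . \]
This gives the first equality by induction. The second follows from $\Gamma_i^2=(\Phi-\Theta_i)^2=\Theta_i^2$.

Put $Z=\bigsqcup Z_i$ and $\cJ=I_Z\otimes\varphi^*T_{\P^1}(-\Theta)$. If $\xi$ is a vector field tangent to $G$, then $\xi(\vartheta)/\vartheta$ is regular and
\begin{equation}\label{eq:leibniz}
\xi(\vartheta\gamma)=\vartheta\Big(\gamma\,\frac{\xi(\vartheta)}{\vartheta}+\sum_j\frac{\gamma}{\gamma_j}\,\xi(\gamma_j)\Big)\in\vartheta I_Z .
\end{equation}
Since $(\pi,\varphi)$ is generically finite, we obtain an exact sequence defining a sheaf $\cN$:
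\begin{equation}\label{eq:N}
0\to T_S(-\log G)\xrightarrow{\ (d\pi,\,d\varphi)\ }\pi^*T_T\oplus\cJ\to\cN\to0 .
\end{equation}
Over the generic point of $T$, we have $\cN=\varphi^*T_{\P^1}/T_{S/T}$. Thus $\pi_*\cN$ has rank $2k-2$, and its generic fiber is the tangent space to the Hurwitz space.

\smallskip\noindent\emph{Step 2: comparison with $T_W$.}
Carry out the construction of Situation~\ref{sit} for the geometric generic complete intersection, and spread it out. This gives families
\[ \cS\xrightarrow{\ \pi\ }\cB\to U,\qquad\varphi\colon\cS\to\P^1, \]
where $U$ is \'etale over the Grassmannian of complete intersections. We take $T$ to be a general fiber of $\cB\to U$. After shrinking $U$, the families $\cS$ and $\cB$ are smooth over $U$, all the divisors above extend to relative divisors, and $G$ extends to a relative simple normal crossings divisor $\mathcal G$. The evaluation map $\cB\to W$ is smooth, so $T_{\cB}|_T\to T_W|_T$ is surjective.

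Let $\partial$ be a local section of $T_{\cB}|_T$. Locally on $S$, choose a section $\xi$ of $T_{\cS}(-\log\mathcal G)|_S$ with the same image as $\partial$ in the tangent space of $U$. Formula \eqref{eq:leibniz} also holds on $\cS$, so
\[ (d\pi(\xi)-\partial,\ d\varphi(\xi))\in\pi^*T_T\oplus\cJ . \]
Two choices of $\xi$ differ by a section of $T_S(-\log G)$. We thus obtain a homomorphism
\[ \kappa\colon T_{\cB}|_T\to\pi_*\cN . \]
At the generic point of $T$, it is the differential of the classifying map to $V_k(\theta)$. Hence $T_W|_T$ and $\operatorname{im}(\kappa)/\text{torsion}$ are torsion-free quotients of $T_{\cB}|_T$ that agree generically, so they are equal. As $\operatorname{im}(\kappa)$ has full rank in $\pi_*\cN$, it follows that
\begin{equation}\label{eq:chi}
\chi(T_W|_T)\le\chi(\pi_*\cN).
\end{equation}

\smallskip\noindent\emph{Step 3: $R^1\pi_*\cN=0$.}
The functor $R^1\pi_*$ is right exact and $R^1\pi_*\cO_S=0$. So it vanishes on the image of $\pi^*T_T$ in $\cN$, and it suffices to treat the quotient
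\[ \mathcal Q=\cJ/d\varphi\big(T_S(-\log G)\big). \]
Put $\Psi=(\pi,\varphi)\colon S\to T\times\P^1$. The support of $\mathcal Q$ lies in finitely many fibers of $\varphi$, so the support of $\Psi_*\mathcal Q$ is finite over $T$. By the Leray spectral sequence and the right exactness of $R^1\Psi_*$, it is enough to prove that $R^1\Psi_*\cJ=0$.

The sheaf $R^1\Psi_*\cO_S$ has finite support, and its direct image on $T$ is a quotient of $R^1\pi_*\cO_S$. Thus it is zero. This proves the assertion away from the curves $T\times\{t_i\}$. Over a neighborhood of $T\times\{t_i\}$, the sheaf $\cJ\cong I_{Z_i}(\Gamma_i)$ is a quotient of $\bigoplus_j\cO_S(\Gamma_{ij})$. Since $\Gamma_{ij}$ is finite over $T$, the sequence
\[ 0\to\cO_S\to\cO_S(\Gamma_{ij})\to\cO_{\Gamma_{ij}}(\Gamma_{ij})\to0 \]
shows that $R^1\Psi_*\cO_S(\Gamma_{ij})=0$, as required.

\smallskip\noindent\emph{Step 4: Riemann--Roch.}
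Let $g$ be the genus of $T$. We have $\Phi^2=\Phi\cdot\Theta=0$ and $K_S\cdot\Phi=K_{S/T}\cdot\Phi+k(2g-2)$. Therefore
\begin{align*}
\chi(\pi^*T_T)&=3(1-g),\\
\chi(\cJ)&=(2k+1)(1-g)-K_{S/T}\cdot\Phi+\tfrac12(\Theta^2+K_{S/T}\cdot\Theta)-\length Z,\\
\chi(T_S(-\log G))&=6(1-g)-2\rho-\sum_{C\subseteq G}(C^2+1).
\end{align*}
The last line uses $T_S/T_S(-\log G)=\bigoplus_C\cO_C(C)$. By \eqref{eq:length} and \eqref{eq:N},
\[ \chi(\cN)=(2k-2)(1-g)-K_{S/T}\cdot\Phi+2\rho+\frac12K_{S/T}\cdot\Theta+\frac12\sum_{i,j}\Gamma_{ij}^2+\sum_{C\subseteq G}(C^2+1). \]
By Step 3 this equals $\chi(\pi_*\cN)$. Since $\chi(T_W|_T)=(2k-2)(1-g)-K_W\cdot T$, the proposition follows from \eqref{eq:chi}.
\end{proof}

\section{Counting degenerations}

\subsection{The contribution of a base point}
Let $p$ run over the centers of the blow-ups in $S\to S_0$, including infinitely near points. Let $e_p$ be the total transform of the exceptional curve over $p$. Define
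\[ m_p=\Phi\cdot e_p,\qquad \alpha_{ip}=(\Gamma_{ij}\cdot e_p)_j,\qquad y_{ip}=\alpha_{ip}-m_p\theta_i,\qquad u_{ip}=\Theta_i\cdot e_p . \]
The vector $\alpha_{ip}$ has nonnegative integer entries with sum $m_p-u_{ip}$. Hence
\begin{equation}\label{eq:u}
u_{ip}\le m_p,\qquad|y_{ip}|^2\ge u_{ip}^2/s_i .
\end{equation}
An elementary transformation of $S_0$ at a base point of multiplicity $m$ changes the self-intersection of the pencil by $(k-m)^2-m^2$. By the choice of $S_0$, and since multiplicities do not increase under blowing up,
\begin{equation}\label{eq:m}
1\le m_p\le k/2 .
\end{equation}

Let $g_p$ be the number of components of $G$ whose image, on the surface containing $p$, is a curve through $p$. Fibers have simple normal crossings, so $g_p\le2$. If $u_{ip}>0$, then one of these components belongs to $\Theta_i$. Thus
\begin{equation}\label{eq:g}
\#\{i:u_{ip}>0\}\le g_p\le2 .
\end{equation}

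\begin{proposition}\label{prop:local}
We have $A\cdot T\le\sum_pm_p$ and $K_W\cdot T\ge\sum_pc_p$, where
\[ c_p=m_p-2+g_p+\sum_i\tau_{ip}-\frac{m_p^2+m_p}{k},\qquad
\tau_{ip}=\frac12\Big(|y_{ip}|^2-u_{ip}\Big(1-\frac{2m_p}{k}\Big)\Big). \]
\end{proposition}

\begin{proof}
Let $\ell$ be the class of a fiber of $\pi$, and let $\sigma$ be the pullback of $-\frac12K_{S_0/T}$. Then $\sigma^2=0$, $\sigma\cdot\ell=1$ and $K_{S/T}=-2\sigma+\sum e_p$. The equations $\Phi^2=\Phi\cdot\Theta_i=0$ give
\[ \Phi\equiv k\sigma+\frac{\sum m_p^2}{2k}\,\ell-\sum m_pe_p,\qquad
\Theta_i\equiv\frac{\sum m_pu_{ip}}{k}\,\ell-\sum u_{ip}e_p . \]
Consequently
\[ K_{S/T}\cdot\Phi=\sum_p\Big(m_p-\frac{m_p^2}{k}\Big),\qquad
K_{S/T}\cdot\Theta_i=\sum_pu_{ip}\Big(1-\frac{2m_p}{k}\Big). \]
For any divisor $D$ with $D\cdot\ell=d$, the class $D-\frac dk\Phi$ is a combination of $\ell$ and the $e_p$. Taking its square gives
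\begin{equation}\label{eq:square}
D^2=\frac{2d}{k}\,D\cdot\Phi-\sum_p\Big(D\cdot e_p-\frac{d\,m_p}{k}\Big)^2 .
\end{equation}
In particular $\sum_j\Gamma_{ij}^2=-\sum_p|y_{ip}|^2$.

Each component of $G$ is the strict transform either of an exceptional curve or of a fiber of $S_0$. Let $f$ be the number of components of the second kind. Each blow-up on a component lowers its self-intersection by one, so
\[ -\sum_{C\subseteq G}(C^2+1)=\sum_pg_p-f . \]
A component of the second kind is contracted by $\varphi$, so the multiplicities of the base points on it sum to $k$. Hence $f\le\sum m_p/k$. Substituting in Proposition~\ref{prop:main} gives the bound for $K_W\cdot T$.

Finally, the divisors containing a given point of $\P^1$ form a hyperplane in $\Sym^{2k-2}\P^1$. So $A\cdot T$ is the intersection number of $\Phi$ with the closure of the ramification divisor of the generic cover. That closure is part of the ramification divisor of $(\pi,\varphi)$, whose class is $K_{S/T}+2\Phi$. As $\Phi$ is nef, $A\cdot T\le K_{S/T}\cdot\Phi\le\sum m_p$.
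\end{proof}

Put $Y_p=\sum_i|y_{ip}|^2$. Call $p$ \emph{special} if $m_p=2$ and $Y_p=0$. Special points can occur only if $\theta_i=(\frac12,\frac12)$ for every $i$, and they satisfy
\begin{equation}\label{eq:special}
c_p\ge-6/k .
\end{equation}

\begin{lemma}\label{lem:positive}
Assume that $\sum\delta_i>2$. There are constants $c>0$ and $k_1$, depending only on $\theta$, such that
\[ c_p\ge c\,(m_p+Y_p) \]
whenever $k\ge k_1$ and $p$ is not special.
\end{lemma}

\begin{proof}
We omit the index $p$ from all quantities except $c_p$ and $g_p$. Put $s=\max s_i$ and $I=\{i:u_i>0\}$. For $i\notin I$ we have $\tau_i\ge|y_i|^2/2$ by \eqref{eq:m}. For $i\in I$ we have $\tau_i\ge(|y_i|^2-u_i)/2$, and \eqref{eq:u} gives the two estimates
\begin{equation}\label{eq:tau}
\tau_i\ge\frac{|y_i|^2}{4}-\frac s4,\qquad\tau_i\ge-\frac m2+\frac1{2s}.
\end{equation}
The first, together with \eqref{eq:m} and \eqref{eq:g}, yields
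\begin{equation}\label{eq:coarse}
c_p\ge\frac{m+Y}{4}-s-3 .
\end{equation}
It therefore suffices to find a constant $c'>0$ with $c_p\ge c'$. Indeed, \eqref{eq:coarse} then gives $m+Y\le4(1+(s+3)/c')\,c_p$.

If $m\ge4s+16$, then $c_p\ge1$ by \eqref{eq:coarse}. For the remaining values of $m$, the term $(m^2+m)/k$ tends to zero uniformly as $k$ grows. So we need only a positive lower bound, depending on $\theta$, for
\[ b\coloneqq m-2+g_p+\sum_i\tau_i . \]

Suppose first that $m=1$, and let $n_i=1-u_i$ be the sum of the entries of $\alpha_i$. If $n_i\ge1$, then $|y_i|^2\ge n_i(1-2\theta_{i1})+|\theta_i|^2$. Since $1-\theta_{i1}\ge1/k$, this gives
\[ \tau_i\ge\frac{\delta_i}{2}+(n_i-1)\Big(1-\theta_{i1}-\frac1k\Big)\ge\frac{\delta_i}{2}. \]
If $n_i=0$, then $i\in I$ and $\tau_i\ge(|\theta_i|^2-1)/2\ge\delta_i/2-1$. By \eqref{eq:g},
\[ b\ge\frac12\sum_i\delta_i-1>0 . \]

Suppose next that $m\ge2$ and $I\ne\emptyset$. The second estimate in \eqref{eq:tau} gives
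\[ b\ge(m-2)\Big(1-\frac{\#I}{2}\Big)+\frac{\#I}{2s}\ge\frac1{2s}. \]

Finally, suppose that $m\ge2$ and $I=\emptyset$. Then $b\ge m-2+Y/2$, which is at least $1$ if $m\ge3$. If $m=2$, then $Y\neq0$ because $p$ is not special. In that case $Y\ge1/N^2$, where $N$ is a common denominator of the $\theta_{ij}$.
\end{proof}

\subsection{Special points}
Special points are controlled by the others. The argument compares the general splitting type of a rank two bundle with its degrees on the exceptional curves. It is a form of the familiar fact that jumping loci are effective.

\begin{lemma}\label{lem:special}
Assume that $r\ge3$ and that $\theta_i=(\frac12,\frac12)$ for all $i$. Then the number of special points is at most $4\sum_pY_p$.
\end{lemma}

\begin{proof}
The curves $\Gamma_{11},\Gamma_{21},\Gamma_{31}$ are pairwise disjoint. Their equations therefore define a rank two vector bundle $\cE$ by
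\[ 0\to\cO_S\to\bigoplus_{i=1}^3\cO_S(\Gamma_{i1})\to\cE\to0, \]
with $c_1(\cE)=\sum_{i\le3}\Gamma_{i1}$ and $c_2(\cE)=0$. By \eqref{eq:square},
\[ 4c_2(\cE)-c_1(\cE)^2=-\sum_{i=1}^3\Gamma_{i1}^2\le\sum_pY_p . \]

Write $k=2a$. On a general fiber of $\pi$, the bundle $\cE$ is the cokernel of three binary forms of degree $a$. These forms are general, by Lemma~\ref{lem:interpolation} and the generality of $T$. For the triple $(x^a,x^hy^{a-h},y^a)$ with $h=\lfloor a/2\rfloor$, the cokernel is $\cO(a+h)\oplus\cO(2a-h)$. By semicontinuity, the two summands of $\cE$ on the generic fiber of $\pi$ differ in degree by some $d\in\{0,1\}$.

Let $L\subseteq\cE$ be a saturated line subsheaf extending a summand of maximal degree on the generic fiber. Put $D=2c_1(L)-c_1(\cE)$, so that $D\cdot\ell=d$. The quotient $\cE/L$ is a line bundle twisted by an ideal of finite colength, and hence
\[ 4c_2(\cE)-c_1(\cE)^2\ge-D^2 . \]
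The bundle $\cE$ is trivial on a general fiber of $\varphi$, so $D\cdot\Phi\le0$. Now \eqref{eq:square} gives
\[ \sum_pY_p\ \ge\ -D^2\ \ge\ \sum_p\Big(D\cdot e_p-\frac{d\,m_p}{k}\Big)^2 . \]
At a special point, $c_1(\cE)\cdot e_p=3$, so $D\cdot e_p$ is odd. Also $d\,m_p/k\le1/2$. Each special point thus contributes at least $1/4$ to the last sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}\textup{(2)}]
Let $\Sigma$ be the sum of $m_p+Y_p$ over the points that are not special, and let $\nu$ be the number of special points. If $\nu>0$, then every $\delta_i$ equals $1/2$, so $r\ge5$ and Lemma~\ref{lem:special} applies. In all cases $\nu\le4\Sigma$.

Suppose that $k\ge\max\{k_1,48/c\}$. Proposition~\ref{prop:local}, Lemma~\ref{lem:positive} and \eqref{eq:special} give
\[ K_W\cdot T\ge c\,\Sigma-\frac{6\nu}{k}\ge\frac c2\,\Sigma,\qquad A\cdot T\le\Sigma+2\nu\le9\,\Sigma . \]
Hence $K_W\cdot T\ge\frac c{18}\,A\cdot T$. The constant depends neither on $W$ nor on the very ample system defining $T$. By Proposition~\ref{prop:criterion}, the variety $V_k(\theta)$ is of general type.
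\end{proof}

\section{Rational curves on surfaces}

Let $q\colon X\to\P^1$ be a smooth projective surface with general fiber $F\cong\P^1$. Assume that all fibers are reduced, and that the singular ones are
\[ q^{-1}(t_i)=\sum_{j=1}^{s_i}C_{ij},\qquad1\le i\le r, \]
with $r\ge1$. Let $\beta$ be a class with $k=\beta\cdot F\ge3$ and $\beta\cdot C_{ij}>0$ for all $i,j$. After ordering the components, the numbers $\theta_{ij}=\beta\cdot C_{ij}/k$ form a type.

\begin{proposition}\label{prop:fibration}
Put $d=-K_X\cdot\beta-2k$.
\begin{enumerate}
\item Suppose that $d\ge-1$ and $M(\beta)\neq\emptyset$. Then $M(\beta)$ is irreducible, its general member is birational onto its image, and there is a dominant rational map $M(\beta)\dashrightarrow V_k(\theta)$ whose general fiber is birational to $\P^{d+1}$.
\item These hypotheses hold for $\beta+bF$ when $b\gg0$.
\end{enumerate}
\end{proposition}

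\begin{proof}
Let $f$ be a general member of a component of $M(\beta)$, and put $\varphi=q\circ f$. Being a general free curve, $f$ avoids the finitely many critical points of $q$. So there is an exact sequence
\begin{equation}\label{eq:tangent}
0\to\cO_{\P^1}(d)\to f^*T_X\to\varphi^*T_{\P^1}\to0 .
\end{equation}
As $H^1(\cO(d))=0$, the map $f\mapsto\varphi$ between spaces of morphisms is smooth at $f$. Thus $\varphi$ is a general map of degree $k$. Setting $D_{ij}=f^{-1}(C_{ij})$ defines a rational map to $V_k(\theta)$. By Lemma~\ref{lem:irreducible}, it is dominant on each component.

The cover $\varphi$ has no intermediate covers, so $f$ is either birational onto its image or a multiple cover of a section of $q$. The latter is impossible, since $f$ meets at least two components of a singular fiber.

Fix a point $(\varphi,(D_{ij}))$ of $V_k(\theta)$. The base change $X_\varphi\to\P^1$ is a smooth surface, because $\varphi$ is unramified over the $t_i$. The partitions select one component in each of its singular fibers. Since this component has multiplicity one, all the others can be contracted by successive blow-downs of $(-1)$-curves. We obtain a Hirzebruch surface $\mathbb F$ and a finite set $B\subseteq\mathbb F$, the image of the contracted curves. Lifts of $\varphi$ to $X$ that induce the given partitions correspond to sections of $\mathbb F$ avoiding $B$.

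Such a lift has the same degree as $\beta$ on every component of every fiber of $q$. Its class is therefore $\beta+bF$ for an integer $b$, and the corresponding section has self-intersection $d+2b$. Sections of $\mathbb F$ with a given self-intersection lie in a single linear system. For self-intersection $d\ge-1$, that system has dimension $d+1$. So the general fiber of $M(\beta)\dashrightarrow V_k(\theta)$ is open in $\P^{d+1}$, which proves (1).

For $b\gg0$ the relevant linear system on $\mathbb F$ is very ample. Its general member avoids $B$ and gives a curve of class $\beta+bF$, which is free by \eqref{eq:tangent}. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The type of $n\beta+bF$ does not depend on $n$ or $b$, and it satisfies
\[ 1-\theta_{i1}=\frac{\mu_i}{\beta\cdot F},\qquad\delta_i=\frac{2\mu_i^2}{(\beta\cdot F)^2}. \]
Put $k=n\,\beta\cdot F$. For $b\gg0$, Proposition~\ref{prop:fibration} shows that $M(n\beta+bF)$ is irreducible and maps dominantly to $V_k(\theta)$ with rational general fiber.

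In case (1) the base is unirational by Theorem~\ref{thm:C}. A fibration with rationally connected base and general fiber has rationally connected total space \cite{GHS03}. In case (2) the base is of general type for $n\gg0$. It is then not uniruled, so it is the MRC quotient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Projection from $\Lambda$ is a conic bundle with $F=H-\Lambda$. It has exactly five singular fibers, each a pair of distinct lines. Our class is
\[ \beta=(2n+1)H+nF . \]
Thus $k=4n+2$, every $\theta_i$ equals $(\frac12,\frac12)$, and $\sum\delta_i=5/2$. Also $-K_X\cdot\beta=8n+3$, so $d=-1$.

General tangent plane sections and general conics in $|F|$ are free rational curves. Joining $2n+1$ of the former and $n$ of the latter in a tree, and smoothing it \cite[II.7.6]{Kol96}, shows that $M(\beta)$ is nonempty. By Proposition~\ref{prop:fibration}, the space $M(\beta)$ is irreducible and birational to $V_k(\theta)$. It has dimension $8n+2$, and it is of general type for $n\gg0$ by Theorem~\ref{thm:C}.

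It remains to note that every component of the variety of irreducible rational curves of class $\beta$ has dimension at least $-K_X\cdot\beta-1>0$. Its members therefore cover $X$, and its general member is free. So this variety is birational to $M(\beta)$.
\end{proof}

\section{Complements and further questions}

\subsection{Unbalanced types}
Theorem~\ref{thm:C} is sharp when the fibers are divided equally. For other types there is a gap between its two hypotheses, which we have not closed.

\begin{question}
Is $V_k(\theta)$ of general type for $k\gg0$ whenever $\sum_i(1-\theta_{i1})>2$?
\end{question}

\subsection{Anticanonical classes}
When $d\le-2$, the space $M(\beta)$ has smaller dimension than $V_k(\theta)$, and Proposition~\ref{prop:fibration} does not apply. This is the case for $\beta=-nK_X$ on a cubic surface, where $d=-n$.

\begin{question}
Let $X$ be a del Pezzo surface of degree at most three. Is $M(-nK_X)$ of general type for $n\gg0$?
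\end{question}

\subsection{Unirationality over a field}
Let $X$ be a relatively minimal conic bundle over a field $K$ of characteristic zero. The two components of each geometric singular fiber are Galois conjugate. A multisection defined over $K$ therefore meets them equally often, and its type consists of halves. A $K$-rational multisection makes $X$ unirational, and it is natural to look for one by parametrizing $V_k(\theta)$. Theorem~\ref{thm:C} shows that this is impossible in large degree once $r\ge5$.

This does not obstruct unirationality, since the multisections may lie over proper subvarieties of $V_k(\theta)$ or in its boundary. Indeed, Koll\'ar--Mella \cite{KM17} proved that conic bundles with a rational point and at most seven singular fibers are unirational. The open case of many singular fibers leads to the following question.

\begin{question}
Suppose that all fibers are halved, that $r$ is large, and that the $t_i$ are very general. Does $V_k(\theta)$ contain any rational curve?
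\end{question}

\end{document}
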